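\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Tr}{\mathcal T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of localization]{Absence of Localization for Almost-Periodic and Random Operators with Power-law Long-range Hopping: The Sharp Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the delocalization half of Anderson's criterion for translation invariant hopping on $\Z^d$. For every stationary potential, of any strength, and almost every hopping with $|\phi_n|\le\varepsilon|n|^{-s}$, $d/2<s\le d$, the spectrum is purely continuous. For i.i.d.\ potentials with a positive continuous density, the same holds for every bounded hopping of exact order $s\in(d/2,d)$, and for almost every hopping under a non-summable envelope. As an application, $s=d$ is the exact threshold for localization in the Maryland model and other monotone quasi-periodic models. We also show that the quantum kicked rotor with a sawtooth kick has no eigenvalues.
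\end{abstract}

\maketitle

\section{Introduction}
Dipolar excitons, nuclear spins and kicked rotors with singular kicks all lead to operators
\begin{align}\label{H}
H=T_\phi+V,\qquad (T_\phi u)_n=\sum_{m\in\Z^d}\phi_{n-m}u_m,\qquad (Vu)_n=V_nu_n,
\end{align}
in which $|\phi_n|$ decays like a power $|n|^{-s}$. The expected picture goes back to Anderson \cite{And58}. Among the $L^d$ sites within distance $L$ of the origin, one has an energy within about $L^{-d}$ of that of the origin, and the two are coupled with strength $L^{-s}$. So a strong potential should localize the particle if $s>d$, and should fail to do so, however strong it is, if $s\le d$. Levitov \cite{Lev90} developed this argument at the critical value $s=d$. An analogous transition is predicted for the kicked rotor \cite{GW05,CL26}.

The first half of this criterion is now well established. Aizenman and Molchanov \cite{AM93} proved it for random potentials; see \cite{JS26a,JS26b} for recent extensions. For almost-periodic potentials, Shi \cite{Shi23} carried the reducibility method of \cite{Cra83,BLS83,Pos83} over to power-law hopping by a Nash-Moser iteration. His condition was $s>\tau+d$, with $\tau$ the Diophantine exponent, and he suggested that it might be sharp. Cao, Shi and Wang \cite{CSW26} lowered it to $s>\tau$ for monotone potentials. For almost every frequency this means $s>d$.

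Much less is known about the second half. There are results for hopping matrices with independent entries, for example \cite{vSW19}, and Aizenman and Warzel \cite{AW13,AW16} showed how resonances produce continuous spectrum once tunnelling amplitudes are under control. We know of no proof of the second half for \eqref{H}, even with an i.i.d.\ potential. There are two obstacles. First, two distant states are not coupled by $\phi_n$ but by an effective hopping, which involves all other sites and could be far smaller. The physics literature finds such a cancellation for $\phi_n=|n|^{-s}$, where $T_\phi$ is unbounded \cite{NKK19}. Second, an almost-periodic potential has no local randomness with which to create resonances.

In this paper we overcome both obstacles for bounded $T_\phi$. Theorem \ref{thm1} shows that for $d/2<s\le d$ and almost every hopping there is no eigenvalue at all, whatever the stationary potential. Theorem \ref{thm2} treats a \textit{prescribed} hopping with $s<d$ and a random potential. Theorem \ref{thm3} shows that for random potentials non-summability alone suffices, for almost every hopping. Theorem \ref{thm4} gives explicit deterministic examples at $s=d=1$.

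The proof of Theorem \ref{thm1} varies a single coefficient $\phi_r$. Eigenvectors of the same shape at distance $r$ with nearly equal energies must exist, by the pigeonhole principle. Each such pair survives only for a short interval of values of $\phi_r$, and on a neighboring interval the particle tunnels from $0$ to $r$. Tunnelling to a single distant spot is asymptotically impossible, for the point and the continuous spectrum alike. In Theorem \ref{thm2} the hopping is fixed, and we exclude cancellation by subharmonicity in the energy, in the spirit of Herman \cite{Her83}. The resonance count and the zero-one law used there are variants of arguments in \cite{AW13,AW16}, and the passage to spectral measures is that of Simon and Wolff \cite{SW86}. Theorem \ref{thm4} is a noncommutative version of an argument of Iwanik, Lema\'nczyk and Mauduit \cite{ILM99} for cocycles with jumps.

Two questions remain open. We do not reach the exactly homogeneous dipolar kernel in dimension $d\ge2$, only its typical perturbations of vanishing relative size (Example \ref{dipole}). And we do not decide whether the continuous spectrum is singular or absolutely continuous.

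\subsection{Structure of paper}
The results and their applications are stated in \S2. Standard tools and a tame estimate are collected in \S3. The core of the paper is \S4, which contains three estimates on the interaction of two distant sites. The theorems are proved in \S5, and the tame estimate in the appendix.

\section{Main results}

\subsection{Potentials and hoppings}
We write $|n|=\max_j|n_j|$ and $e(t)=e^{2\pi it}$. A potential is \textit{stationary} if $V_n(\omega)=v(\vartheta_n\omega)$, where $\vartheta$ is a measure preserving action of $\Z^d$ on a probability space $(\Omega,\P)$ and $v:\Omega\to\R$ is measurable. This includes all almost-periodic and all i.i.d.\ potentials. No bound on $v$ is assumed, so any coupling constant can be absorbed in $V$.

A hopping $\phi$ is \textit{admissible} if it is real and even, $\phi_0=0$, and $T_\phi$ is bounded on $\ell^2(\Z^d)$. An \textit{envelope} is an even sequence $a_r\ge0$ with $a_0=0$ and $a_r\le C|r|^{-s_0}$ for some $s_0>d/2$. For an admissible $\phi^0$ and an envelope $a$, let
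\begin{align*}
\mathfrak B(\phi^0,a)=\{\phi\ \text{real and even}:\ |\phi_r-\phi^0_r|\le a_r\ \text{for all}\ r\}.
\end{align*}
We give this set the product of the normalized Lebesgue measures, with one factor for each pair $\pm r$. By the Salem-Zygmund inequality \cite[Chapter 6]{Kah85}, almost every $\phi\in\mathfrak B(\phi^0,a)$ is admissible.

\subsection{The main results}
\begin{thm}\label{thm1}
Let $V$ be any stationary potential. Let $\phi^0$ be admissible, and let the envelope satisfy $a_r\ge\varepsilon|r|^{-d}$ for some $\varepsilon>0$ and all $r\ne0$. Then for almost every $\phi\in\mathfrak B(\phi^0,a)$ and almost every $\omega$, the operator $H$ has no eigenvalues.
\end{thm}

For a random potential no genericity of the hopping is needed below the critical exponent. Let $\mu_x$ be the spectral measure of $\delta_x$ for $H$.

\begin{thm}\label{thm2}
Let the $V_n$ be i.i.d.\ with a density that is continuous and positive on $\R$. Let $d/2<s<d$, and let $\phi$ be admissible with
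\begin{align}\label{order}
|\phi_x|\le C|x|^{-s},\qquad \limsup_{L\to\infty}L^{2s-d}\sum_{L\le|x|<2L}\phi_x^2>0.
\end{align}
Then almost surely $H$ has no eigenvalues. Moreover, for every $x$ and $\mu_x$-almost every $E$,
\begin{align}\label{dim}
\limsup_{\eta\to0}\frac{\log\mu_x([E-\eta,E+\eta])}{\log\eta}\ge1-\frac sd.
\end{align}
\end{thm}

\begin{thm}\label{thm3}
Let the $V_n$ be i.i.d.\ with a density that is continuous almost everywhere. Let $\phi^0$ be admissible, and let the envelope satisfy $\sum_ra_r=\infty$. Then for almost every $\phi\in\mathfrak B(\phi^0,a)$, almost surely $H$ has no eigenvalues.
\end{thm}

\begin{rem}
If $\sum_r|\phi_r|^p<\infty$ for some $p<1$, then the spectrum is pure point at large disorder, for instance for uniformly distributed $V_n$ \cite{AM93}. So the exponent $1$ in Theorem \ref{thm3} is optimal.
\end{rem}

In the last result $X$ denotes the position operator on $\ell^2(\Z)$, and the symbol of $T_\phi$ is $\sum_n\phi_ne(nk)$, $0\le k<1$.

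\begin{thm}\label{thm4}
Let $d=1$ and $\kappa\in\R\setminus\{0\}$.
\begin{itemize}
\item[(i)] Let $\phi_0=0$ and $\phi_n=i\kappa/(2\pi n)$ for $n\ne0$. For every stationary potential, almost surely $H$ has no eigenvalues.
\item[(ii)] Let $K$ be the convolution with symbol $e(\kappa k)$, $0\le k<1$. For every $\alpha\in\R$ and almost every $b$, the operator $U=e(\alpha X^2+bX)K$ has no eigenvalues.
\end{itemize}
\end{thm}

The operator $U$ is the Floquet operator of the quantum kicked rotor with a sawtooth kick. The parameters $\alpha$ and $b$ encode the period and the quasi-momentum. So for this kick there is no dynamical localization, at any strength or period.

\subsection{Application to almost-periodic and random operators}

\begin{ex}[Monotone potentials]
Let $f$ be $1$-periodic with $f(t')-f(t)\ge c(t'-t)$ for $0\le t<t'<1$, where $c>0$ and $f(0)=-\infty$ is allowed. Examples are $t\bmod1$ and the Maryland potential $-\cot\pi t$. Put
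\begin{align*}
H=\varepsilon T_\phi+f(\theta+n\cdot\vec\omega)\delta_{nn'}.
\end{align*}
Suppose $\operatorname{dist}(n\cdot\vec\omega,\Z)\ge\gamma|n|^{-\tau}$ for $n\ne0$, with $\tau>d$, and $|\phi_n|\le|n|^{-s}$ with $s>\tau$. By \cite[Theorem 1.1]{CSW26}, for small $\varepsilon$ this operator has pure point spectrum at every phase at which it is defined. Together with Theorem \ref{thm1} this gives

\begin{cor}
Let $\mathfrak B_s=\mathfrak B(0,|r|^{-s})$. For almost every $\vec\omega$ the following holds.
\begin{itemize}
\item[(i)] If $s>d$ and $\phi\in\mathfrak B_s$, then for small $\varepsilon$ and almost every $\theta$ the spectrum of $H$ is pure point.
\item[(ii)] If $d/2<s\le d$ and $\varepsilon\ne0$, then for almost every $\phi\in\mathfrak B_s$ and almost every $\theta$ the spectrum of $H$ is purely continuous.
\end{itemize}
\end{cor}
Part (ii) holds for every $\vec\omega$ and every measurable $f$ that is finite almost everywhere. It applies equally to multi-frequency, limit-periodic and skew-shift potentials, with the phase distributed according to Haar measure.
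\end{ex}

\begin{ex}[Oscillating hopping]
Let $\|\cdot\|$ be the Euclidean norm. Theorem \ref{thm2} applies to
\begin{align*}
\phi_x&=\|x\|^{-s}\cos(k\|x\|),& &d\ge2,\ k>0,\ (d+1)/2<s<d,\\
\phi_x&=|x|^{-s}\cos(|x|^{\gamma}),& &d=1,\ 0<\gamma<1,\ 1-\gamma/2<s<1.
\end{align*}
The first symbol is bounded by the asymptotics of Bessel functions and Poisson summation, and the second by \cite[Chapter V, \S5]{Zyg59}. With these kernels the Anderson model with Gaussian or Cauchy potential has purely continuous spectrum at every disorder.
\end{ex}

\begin{ex}[Dipolar hopping]\label{dipole}
The kernel $\phi^0_r=(1-3r_3^2/\|r\|^2)\|r\|^{-3}$ on $\Z^3$ is admissible, being of Calder\'on-Zygmund type. Theorem \ref{thm3} applies with $a_r=\varepsilon|r|^{-3}/\log(2+|r|)$, for any $\varepsilon>0$. The resulting kernels differ from the dipolar one by $o(|r|^{-3})$, and almost all of them give purely continuous spectrum at any prescribed disorder.
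\end{ex}

\section{Preliminaries}

\subsection{The notation}
\begin{itemize}
\item $S^r\delta_n=\delta_{n+r}$, and $X_1,\dots,X_d$ are the position operators.
\item $G(z)=(H-z)^{-1}$, with matrix elements $G(x,y;z)$.
\item $\Lambda_L=\{x\in\Z^d:\ L\le|x|<2L\}$.
\item When $\phi$ is drawn from $\mathfrak B(\phi^0,a)$, the symbols $\P$ and $\E$ refer to the pair $(\phi,\omega)$.
\end{itemize}

\subsection{Spectral tools}
\begin{lem}\label{rage}
For any self-adjoint $H$ on $\ell^2(\Z^d)$ and any $x$,
\begin{align*}
\lim_{R\to\infty}\ \sup_{t_0\ge R,\ |y|\ge R}\ \frac1{t_0}\int_{t_0}^{2t_0}|\langle\delta_y,e^{-itH}\delta_x\rangle|^2dt=0.
\end{align*}
\end{lem}
\begin{proof}
The orbit of the pure point component of $\delta_x$ is precompact. So its value at $y$ tends to $0$ as $|y|\to\infty$, uniformly in $t$. For the continuous component use the RAGE theorem \cite[Theorem 5.8]{CFKS87}: for compact $C$, the time averages of $e^{-itH}Ce^{itH}P_c$ tend to $0$ in norm. Take $C=|\delta_x\rangle\langle\delta_x|$.
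\end{proof}

We also use spectral averaging \cite{SW86}. If $\mu_0^v$ denotes $\mu_0$ with $V_0=v$ and everything else fixed, then
\begin{align}\label{aver}
\int_\R\mu_0^v(\mathcal N)\,dv=|\mathcal N|\quad\text{for every Borel set }\mathcal N\subset\R.
\end{align}

\subsection{Tame property}
The bounded measurable families with $S^{-n}B(\omega)S^n=B(\vartheta_n\omega)$ are called \textit{covariant}. They form a finite von Neumann algebra with trace $\Tr(B)=\E\langle\delta_0,B\delta_0\rangle$. The norms $\|B\|_p=\Tr(|B|^p)^{1/p}$ satisfy H\"older's inequality \cite{FK86}. We have $\|B\|_2^2=\sum_x\E|B(0,x)|^2$, and for a convolution $\|B\|_p$ is the $L^p$ norm of the symbol.

\begin{lem}\label{tame}
Let $V$ be stationary, and let $T=T_\phi$ be admissible with $|\phi_x|\le C|x|^{-s}$, $s>d/2$. Fix an integer $m>s-d/2$. Then for $y=\im z>0$ and $L\ge1$,
\begin{align*}
\sum_{|x|\ge L}\E|(TG(z)T)(0,x)|^2\le C(y^{-1}+y^{-m-1})^2L^{d-2s}.
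\end{align*}
\end{lem}
The proof is in the appendix.

\section{The two-site estimates}

\subsection{Level repulsion and tunnelling}
Fix a unit vector $f$ supported in $\{|n|\le R\}$, an integer $\ell\ge R$ and $0<\delta\le1/16$. Put $f_x=S^xf$, and let $\chi_x$ be the projection onto the sites within distance $\ell$ of $x$. Call $x$ \textit{good} for a self-adjoint operator if there is an eigenvalue $E_x$ such that the projection $\varphi_x$ of $f_x$ onto its eigenspace satisfies
\begin{align}\label{good}
\|\varphi_x-f_x\|\le\frac1{100},\qquad\|(1-\chi_x)\varphi_x\|\le\frac\delta{20}.
\end{align}
The first inequality determines $E_x$ uniquely. Let $\mathcal A_r(\eta)$ be the property that $0$ and $r$ are good and $|E_0-E_r|\le\eta$.

\begin{prop}\label{tunnel}
Let $H_\lambda=A+\lambda B$, where $A$ is self-adjoint and $B=S^r+S^{-r}$.
\begin{itemize}
\item[(i)] If $|r|>2R$, the set of $\lambda$ for which $H_\lambda$ satisfies $\mathcal A_r(\eta)$ has diameter at most $\eta$.
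\item[(ii)] Let $|r|>2\ell$, and let $H_\lambda$ satisfy $\mathcal A_r(\eta)$. If $0<t\le1/\eta$ and $\delta\le t|\lambda'-\lambda|\le4\delta$, then $\|\chi_re^{-itH_{\lambda'}}\chi_0\|\ge\delta/5$.
\end{itemize}
\end{prop}

\begin{proof}
The vectors $f,f_r,f_{-r}$ have disjoint supports. Hence $\langle f,Bf\rangle=\langle f_r,f\rangle=0$ and $\langle f_r,Bf\rangle=1$. Also $\|B\|\le2$ and $\|\varphi_x\|\le1$.

(i) Let $\lambda,\lambda'$ lie in the set, and mark the quantities belonging to $\lambda'$ with a prime. For $x\in\{0,r\}$,
\begin{align*}
(E_0-E_x')\langle\varphi_x',\varphi_0\rangle=(\lambda-\lambda')\langle\varphi_x',B\varphi_0\rangle.
\end{align*}
For $x=0$ we have $|\langle\varphi_0',\varphi_0\rangle|\ge0.98$ and $|\langle\varphi_0',B\varphi_0\rangle|\le0.04$. So $|E_0-E_0'|\le0.05|\lambda-\lambda'|$. For $x=r$ we have $|\langle\varphi_r',\varphi_0\rangle|\le0.02$ and $|\langle\varphi_r',B\varphi_0\rangle|\ge0.96$. So
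\begin{align*}
0.96|\lambda-\lambda'|\le0.02\,(\eta+0.05|\lambda-\lambda'|),
\end{align*}
which gives $|\lambda-\lambda'|\le\eta$.

(ii) Put $\nu=\lambda'-\lambda$. Duhamel's formula, applied twice, gives
\begin{align*}
\langle\varphi_r,e^{-itH_{\lambda'}}\varphi_0\rangle=e^{-itE_0}\langle\varphi_r,\varphi_0\rangle-i\nu\langle\varphi_r,B\varphi_0\rangle\int_0^te^{-i(t-u)E_r-iuE_0}du+\mathcal R,
\end{align*}
with $|\mathcal R|\le2\nu^2t^2\le|\nu|t/2$. Since $t|E_0-E_r|\le1$, the integral has modulus at least $0.95t$. So the middle term has modulus at least $0.9|\nu|t$. By \eqref{good} and $\chi_r\chi_0=0$, the first term is at most $\delta/10$. Replacing $\varphi_0,\varphi_r$ by $\chi_0\varphi_0,\chi_r\varphi_r$ on the left costs at most another $\delta/10$. What remains is at least $0.4\delta-0.2\delta$.
\end{proof}

\subsection{Counting resonances}\label{sec:res}
Let $\phi$ be admissible, and let the $V_n$ be i.i.d.\ with density $\rho$. Fix $z=E+i\eta$ with $\eta\ge0$. If $\eta=0$, assume that
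\begin{align}\label{unique}
\parbox{0.8\textwidth}{almost surely, $E$ is not an eigenvalue of the restriction of $H$ to the complement of any finite set.}
\end{align}
For $x\ne0$, let $u,w\in\ell^2$ solve $(H-z)\psi=0$ outside $\{0,x\}$, with
\begin{align*}
u(0)=w(x)=1,\qquad u(x)=w(0)=0.
\end{align*}
These solutions are almost surely unique, and they exist if $\eta>0$. Since $H$ is real and symmetric,
\begin{align}\label{uw}
(H-z)u=(V_0-\beta_0)\delta_0-g\delta_x,\qquad(H-z)w=-g\delta_0+(V_x-\beta)\delta_x
\end{align}
for some numbers $\beta_0,\beta,g$. The number $g$ is the effective hopping between $0$ and $x$. None of $u,w,\beta,g$ depends on $V_0$ or $V_x$. Pairing the second equation with $w$ gives $\im\beta=\eta\|w\|^2$.

\begin{prop}\label{res}
Let $M,N\ge1$, and let $\eta N\le h_x\le1/M$ for all $x$ in a set $\Lambda\not\ni0$. Let $\mathcal B_x$ be the event that $u,w$ exist and
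\begin{align*}
\|u\|^2,\|w\|^2\le N,\qquad|g|\ge h_x,\qquad\rho\ge\frac1M\ \text{on}\ \Big[\re\beta-\frac1M,\re\beta+\frac1M\Big].
\end{align*}
Then $\sum_{x\in\Lambda}h_x\P(\mathcal B_x)\le5MN$.
\end{prop}

\begin{proof}
Let $\psi$ be the $\ell^2$ solution of $(H-z)\psi=0$ outside $\{0\}$ with $\psi(0)=1$, when it exists. Put $p_x=|\psi(x)|^2/\|\psi\|^2$, and $p_x=0$ if there is no solution. Then $\sum_xp_x\le1$.

The event $\mathcal B_x$ is independent of $V_x$. On it, \eqref{uw} gives $\psi=u+\zeta w$ with $\zeta=g/(V_x-\beta)$. With conditional probability at least $2h_x/M$ we have $|V_x-\re\beta|\le h_x$. In that case $|V_x-\beta|\le2h_x$, so $|\zeta|\ge1/2$ and
\begin{align*}
p_x\ge\frac{|\zeta|^2}{N(1+|\zeta|)^2}\ge\frac1{9N}.
\end{align*}
Thus $\E p_x\ge2h_x\P(\mathcal B_x)/(9MN)$. Sum over $x$.
\end{proof}

\subsection{Absence of cancellation}
In this subsection $x$ is chosen uniformly from $\Lambda_L$, independently of $\omega$.

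\begin{prop}\label{jensen}
Let $V$ be stationary, let $\phi$ be admissible and satisfy \eqref{order} with $s>d/2$, and let $s'>s$. Let $F$ be the set of $E\in\R$ such that
\begin{align*}
L^{s'}G(0,x;E+iL^{-d})\to0\quad\text{in probability as }L\to\infty.
\end{align*}
Then $F$ has Lebesgue measure zero.
\end{prop}

\begin{proof}
Write $T=T_\phi$ and $\Theta(z)=T-TG(z)T$. The resolvent identity gives $G=G_0-G_0\Theta G_0$ with $G_0=(V-z)^{-1}$. Hence, for $x\ne0$,
\begin{align}\label{theta}
\Theta(0,x;z)=-(V_0-z)(V_x-z)G(0,x;z).
\end{align}

By \eqref{order} there are $c>0$ and a sequence $L\to\infty$ along which $|\phi_x|\ge cL^{-s}$ with probability at least $c$. From now on $L$ belongs to this sequence. By Lemma \ref{tame} and Chebyshev's inequality, we can fix $y_0$ so large that the event
\begin{align*}
\mathcal E_L=\{(x,\omega):\ |\Theta(0,x;iy_0)|\ge cL^{-s}/2\}
\end{align*}
has probability at least $c/2$. Define
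\begin{align*}
q_L(z)=\E\big[\log|L^s\Theta(0,x;z)|\ \big|\ \mathcal E_L\big],\qquad\im z>0.
\end{align*}
These functions are subharmonic, and $q_L(iy_0)\ge\log(c/2)$. By Lemma \ref{tame} and the concavity of the logarithm, they are bounded above on compact sets, uniformly in $L$. Such a sequence either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor90}. The first case is excluded by the value at $iy_0$. It therefore suffices to show that if $|F|>0$, then $q_L\to-\infty$ at every point of some disc.

For $\im z\ge L^{-d}$ we have $\|\Theta(z)\|\le CL^d$, so
\begin{align}\label{crude}
\log|L^s\Theta(0,x;z)|\le(s+d)\log L+C.
\end{align}
Let $E\in F$. By \eqref{theta}, $|\Theta(0,x;E+iL^{-d})|\le L^{-s'}$ with probability tending to $1$. This remains true after conditioning on $\mathcal E_L$. Together with \eqref{crude} it gives
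\begin{align*}
\limsup_{L\to\infty}\frac{q_L(E+iL^{-d})}{\log L}\le s-s'\qquad(E\in F).
\end{align*}
On the half-plane $\im z>L^{-d}$ the function $q_L$ is bounded above, so it is dominated by the Poisson integral of its boundary values. Let $\varpi(z)$ be the harmonic measure of $F$ in the upper half-plane. Fatou's lemma gives
\begin{align*}
\limsup_{L\to\infty}\frac{q_L(z)}{\log L}\le(s-s')\varpi(z)+(s+d)(1-\varpi(z)).
\end{align*}
If $|F|>0$, then $\varpi$ is arbitrarily close to $1$ on suitable discs above a density point of $F$. On such a disc the right side is negative.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm4}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose $H$ has an eigenvalue with positive probability. By separability there are a unit vector $f$, supported in some cube $\{|n|\le R\}$, and an interval $J$ of length $1$ with the following property. With probability $2p>0$, some eigenvalue in $J$ has its eigenspace within distance $1/100$ of $f$. Choose $\delta\le1/16$ so small that
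\begin{align}\label{delta}
\frac{\varepsilon p^2}{4^{d+1}\delta}>(4R+1)^d.
\end{align}
Then choose $\ell$ so large that, with probability at least $p$, the origin is good in the sense of \eqref{good} and $E_0\in J$. Put
\begin{align*}
m_j=\varepsilon2^{-(j+2)d},\qquad t_j=\delta/m_j,\qquad\eta_k=m_k/(2\delta).
\end{align*}

\textbf{Step 1: there are many resonant pairs.}
Let $k$ be large, and cut $J$ into at most $2/\eta_k$ intervals of length at most $\eta_k$. In a cube of side $2^k$, let $n$ be the number of good sites $x$ with $E_x\in J$. Count the ordered pairs of such sites, equal or not, whose energies lie in the same interval. By the Cauchy-Schwarz inequality there are at least $n^2\eta_k/2$ of them. Since $\E n^2\ge p^22^{2kd}$, stationarity gives
\begin{align}\label{lower}
\sum_{|r|<2^k}\P(\mathcal A_r(\eta_k))\ge\frac12p^2\eta_k2^{kd}=\frac{\varepsilon p^2}{4^{d+1}\delta}.
\end{align}

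\textbf{Step 2: tunnelling to a distant spot is rare.}
For $r\in\Lambda_{2^j}$, let $\mathcal D_r$ be the event
\begin{align*}
\|\chi_re^{-itH}\chi_0\|\ge\delta/5\quad\text{for all }t\in[t_j,2t_j].
\end{align*}
Let $N_j$ be the number of $r\in\Lambda_{2^j}$ for which $\mathcal D_r$ holds. By unitarity, $\sum_r\|\chi_re^{-itH}\chi_0\|_{\rm HS}^2=(2\ell+1)^{2d}$. Hence $N_j\le25\delta^{-2}(2\ell+1)^{2d}$. By Lemma \ref{rage}, almost surely $N_j=0$ for all large $j$. Dominated convergence gives
\begin{align}\label{Nj}
\E N_j\to0\qquad(j\to\infty).
\end{align}

\textbf{Step 3: resonant pairs force tunnelling.}
Fix $j_0$ with $2^{j_0}>2\ell$. Let $j_0\le j<k$ and $r\in\Lambda_{2^j}$. Freeze $\omega$ and all coefficients except $\lambda=\phi_r=\phi_{-r}$. Then $H=A+\lambda(S^r+S^{-r})$, and $\lambda$ is uniform on an interval $I$ of length $2a_r\ge4m_j$.

By Proposition \ref{tunnel}(i), the set of $\lambda\in I$ for which $\mathcal A_r(\eta_k)$ holds has measure at most $\eta_k$. Suppose it contains a point $\lambda_1$. Then $I$ contains one of the two intervals $\lambda_1\pm[m_j,2m_j]$. For $\lambda'$ in that interval and $t\in[t_j,2t_j]$ we have $\delta\le t|\lambda'-\lambda_1|\le4\delta$ and $t\eta_k\le1$. By Proposition \ref{tunnel}(ii), $\mathcal D_r$ holds on that interval, which has length $m_j$. Integrating over the frozen variables, we obtain
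\begin{align}\label{compare}
\P(\mathcal A_r(\eta_k))\le\frac{\eta_k}{m_j}\P(\mathcal D_r)=\frac{2^{-(k-j)d}}{2\delta}\P(\mathcal D_r).
\end{align}

\textbf{Step 4: conclusion.}
For $2R<|r|<2^{j_0}$, Proposition \ref{tunnel}(i) gives $\P(\mathcal A_r(\eta_k))\le\eta_k/(2a_r)$, which tends to $0$ as $k\to\infty$. For $|r|\le2R$ we bound the probability by $1$. With \eqref{compare} we get
\begin{align*}
\sum_{|r|<2^k}\P(\mathcal A_r(\eta_k))\le(4R+1)^d+o(1)+\frac1{2\delta}\sum_{j=j_0}^{k-1}2^{-(k-j)d}\,\E N_j.
\end{align*}
The last sum tends to $0$ by \eqref{Nj}. This contradicts \eqref{lower} and \eqref{delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $0\le\theta<1-s/d$, and consider the events
\begin{align*}
\mathcal G_x(E)=\{\|G(E+i\eta)\delta_x\|^2=O(\eta^{-\theta})\ \text{as }\eta\to0\}.
\end{align*}
We first show that $\P(\mathcal G_0(E))=0$ for almost every $E$.

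\textbf{Step 1: a zero-one law.}
Choose $y$ with $\phi_y\ne0$. The functions $G(0,0;z)$ and $G(y,0;z)$ are Cauchy transforms of finite measures. Neither vanishes identically, since $z^2G(y,0;z)\to-\phi_y$ as $z\to i\infty$. So their boundary values are finite and non-zero almost everywhere. By Fubini's theorem we may restrict to energies $E$ at which this holds almost surely.

If $\omega'$ differs from $\omega$ only at $y$, then
\begin{align*}
G\delta_0-G'\delta_0=(V_y'-V_y)\,G'(y,0)\,G\delta_y.
\end{align*}
For almost every $\omega\in\mathcal G_0(E)$ there is such an $\omega'\ne\omega$ in $\mathcal G_0(E)$ with $G'(y,0;E+i0)\ne0$. Hence $\mathcal G_0(E)\subset\mathcal G_y(E)$ up to a null set. The two events have the same probability, so they coincide. The shift by $y$ is ergodic, and therefore $\P(\mathcal G_0(E))\in\{0,1\}$.

\textbf{Step 2: probability one forces fast decay.}
Suppose $\P(\mathcal G_0(E))=1$. Let $\eta=L^{-d}$ and $z=E+i\eta$, and let $x$ be uniform in $\Lambda_L$. Given $\delta>0$, there is $C_1$ such that for all large $L$, with probability at least $1-\delta$,
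\begin{gather*}
\|G\delta_0\|^2,\ \|G\delta_x\|^2\le C_1\eta^{-\theta},\qquad|V_x|\le C_1,\\
C_1^{-1}\le|G(0,0)|,\ |G(x,x)|\le C_1,\qquad|G(0,x)|\le(2C_1)^{-1}.
\end{gather*}
The last bound uses $\sum_x|G(0,x)|^2=O(\eta^{-\theta})=o(L^d)$.

Let $\mathsf G$ be the $2\times2$ block of $G$ at $\{0,x\}$. On the above event, $\mathsf G$ and $\mathsf G^{-1}$ are bounded in terms of $C_1$. In the notation of \eqref{uw},
\begin{align*}
\mathsf G^{-1}=\begin{pmatrix}V_0-\beta_0&-g\\-g&V_x-\beta\end{pmatrix},\qquad(u,w)=(G\delta_0,G\delta_x)\,\mathsf G^{-1}.
\end{align*}
So there is $C_2\ge1$, independent of $L$, such that
\begin{align*}
\|u\|^2,\|w\|^2\le C_2\eta^{-\theta},\qquad|\beta|\le C_2,\qquad|G(0,x)|\le C_2|g|.
\end{align*}
Choose $M\ge1$ with $\rho\ge1/M$ on $[-C_2-1,C_2+1]$. Apply Proposition \ref{res} with $\Lambda=\Lambda_L$, $N=C_2\eta^{-\theta}$ and $h_x=A\eta N$, where $A\ge1$ is a constant. For large $L$ we obtain
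\begin{align*}
\P\big(|G(0,x)|\ge AC_2^2L^{-d(1-\theta)}\big)\le\delta+\frac{5M}{A\eta\,\#\Lambda_L}\le\delta+\frac{5M}A.
\end{align*}
Thus $L^{d(1-\theta)}G(0,x;E+iL^{-d})$ is bounded in probability. Since $d(1-\theta)>s$, Proposition \ref{jensen} shows that such energies form a null set. With Step 1, $\P(\mathcal G_0(E))=0$ for almost every $E$.

\textbf{Step 3: the spectral measure.}
Write $G(0,0;z)=(V_0-\sigma(z))^{-1}$, where $\sigma$ does not depend on $V_0$. Then $\eta\|G\delta_0\|^2=|G(0,0)|^2\im\sigma$. By Step 2 and Fubini's theorem, almost surely
\begin{align}\label{sigma}
\limsup_{\eta\to0}\eta^{\theta-1}\im\sigma(E+i\eta)=\infty
\end{align}
for Lebesgue almost every $E$. The exceptional set does not depend on $V_0$. By \eqref{aver}, almost surely \eqref{sigma} holds for $\mu_0$-almost every $E$. Finally,
\begin{align*}
\mu_0([E-\eta,E+\eta])\le2\eta\,\im G(0,0;E+i\eta)\le\frac{2\eta}{\im\sigma(E+i\eta)}.
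\end{align*}
Hence $\liminf_{\eta\to0}\eta^{-\theta}\mu_0([E-\eta,E+\eta])=0$ for $\mu_0$-almost every $E$. Letting $\theta\uparrow1-s/d$ along a sequence proves \eqref{dim} for $x=0$, and stationarity gives it for all $x$. In particular no $\mu_x$ has an atom.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose $H$ has an eigenvalue with positive probability. By stationarity, $\mu_0$ has an atom with positive probability. Let $\mathcal O$ be the set of points at which $\rho$ is continuous and positive. Then $V_0\in\mathcal O$ almost surely.

Consider the set of $E$ that are atoms of $\mu_0^v$ for some $v\in\mathcal O$. It does not depend on $V_0$. By \eqref{aver}, it has positive Lebesgue measure with positive probability. By Fubini's theorem we can fix $E$ satisfying \eqref{unique} such that, with positive probability, there are $\psi_0\in\ell^2$ and $\sigma_0\in\mathcal O$ with
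\begin{align*}
\psi_0(0)=1,\qquad(H-E)\psi_0=(V_0-\sigma_0)\delta_0.
\end{align*}
The vector $\psi_0$ is unique and real. Define $\psi_x,\sigma_x$ in the same way at other sites.

There are $M\ge1$ and a finitely supported real $f$ with $f(0)=1$ such that the following event has probability $p>0$, where $c=(100\|f\|)^{-1}$ and $f_x=S^xf$:
\begin{align*}
\mathcal F_x:\quad\|\psi_x-f_x\|\le c,\quad|V_x|,|\sigma_x|\le M,\quad\rho\ge\frac1M\ \text{on}\ \Big[\sigma_x-\frac2M,\sigma_x+\frac2M\Big].
\end{align*}
For fixed $\phi$ the shift is mixing. Averaging over $\phi$ with Jensen's inequality gives $\lim_{|x|\to\infty}\P(\mathcal F_0\cap\mathcal F_x)\ge p^2$. On $\mathcal F_0\cap\mathcal F_x$, both $\psi_0(x)$ and $\psi_x(0)$ tend to $0$ in probability. With $D=1-\psi_0(x)\psi_x(0)$, the quantities of \S\ref{sec:res} at $z=E$ are
\begin{align*}
u=\frac{\psi_0-\psi_0(x)\psi_x}D,\qquad w=\frac{\psi_x-\psi_x(0)\psi_0}D,\qquad V_x-\beta=\frac{V_x-\sigma_x}D.
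\end{align*}
So for large $|x|$ the following event has probability at least $p^2/2$:
\begin{align*}
\mathcal C_x:\quad\|u-f\|,\ \|w-f_x\|\le2c,\quad\rho\ge\frac1M\ \text{on}\ \Big[\beta-\frac1M,\beta+\frac1M\Big].
\end{align*}

Now let $a_x>0$, and freeze everything except $\lambda=\phi_x=\phi_{-x}$. Suppose $\mathcal C_x$ holds for two values $\lambda,\lambda'$. By \eqref{uw}, $\langle w',(H-E)u\rangle=-g$ and $\langle(H'-E)w',u\rangle=-g'$. Therefore
\begin{align*}
g'-g=(\lambda-\lambda')\langle w',(S^x+S^{-x})u\rangle.
\end{align*}
For large $|x|$ the inner product is at least $\|f\|^2-8c\|f\|-8c^2\ge1/2$. Hence, for any $\delta>0$, the values of $\lambda$ for which $\mathcal C_x$ holds and $|g|<\delta a_x$ form a set of diameter at most $4\delta a_x$. This set has probability at most $2\delta$. With $\delta=p^2/8$ we get, for all large $|x|$,
\begin{align*}
\P\big(\mathcal C_x\cap\{|g|\ge\delta a_x\}\big)\ge p^2/4.
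\end{align*}
Apply Proposition \ref{res} with $\eta=0$, $N=(\|f\|+1)^2$ and $h_x=\delta a_x$, and integrate over $\phi$. It follows that $\sum_xa_x<\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
For a covariant $B$, let $\rk B=1-\Tr(P_{\ker B})$. This rank is subadditive and does not increase when $B$ is multiplied by a covariant operator. For covariant projections, $\Tr(P\wedge Q)\ge\Tr(P)+\Tr(Q)-1$.

In case (i) let $A=(H-i)(H+i)^{-1}$. In case (ii) let $A=e(y)U$, which is covariant over the skew-shift $(y,b)\mapsto(y+b+\alpha,b+2\alpha)$ on $(\R/\Z)^2$. For $0<\xi<1$ put $A_\xi=e(\xi X)Ae(-\xi X)$. This conjugation fixes diagonal operators and replaces $k$ by $k+\xi$ in symbols.

The symbol in (i) is $\kappa(k-\frac12)$. So outside an interval of length $\xi$, the conjugation adds $\kappa\xi$ to the symbol in (i) and multiplies the symbol by $e(\kappa\xi)$ in (ii). Define
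\begin{align*}
\tilde A_\xi=\frac{H+\kappa\xi-i}{H+\kappa\xi+i}\ \ \text{in case (i)},\qquad\tilde A_\xi=e(\kappa\xi)A\ \ \text{in case (ii)}.
\end{align*}
Then $\rk(A_\xi-\tilde A_\xi)\le\xi$, by the resolvent identity in case (i). Hence $\rk(A_\xi^t-\tilde A_\xi^t)\le t\xi$ for integers $t\ge1$.

Suppose there are eigenvalues with positive probability. Let $Q$ be the projection onto the pure point subspace. In case (i) we restrict it to a bounded energy interval, chosen so that $\Tr(Q)>0$. Fix a small $\theta\in(0,\Tr(Q))$, put $\xi=\theta/t$, and let $t\to\infty$. Then $A^{-t}\tilde A_\xi^t\to e^{i\theta\Phi}$ in norm, where $\Phi=2\kappa(1+H^2)^{-1}$ in case (i) and $\Phi=2\pi\kappa$ in case (ii). Since $\theta$ is small, $|e^{i\theta\Phi}-1|\ge c>0$ on the range of $Q$.

Let $Q_t$ be the projection onto $\operatorname{Ran}Q\cap\ker(A_\xi^t-\tilde A_\xi^t)$. Then $\Tr(Q_t)\ge\Tr(Q)-\theta$, and
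\begin{align*}
\|(A_\xi^t-A^t)Q\|_2\ge\|(\tilde A_\xi^t-A^t)Q_t\|_2\ge(c-o(1))(\Tr(Q)-\theta)^{1/2}.
\end{align*}
On the other hand,
\begin{align*}
\|(A_\xi^t-A^t)Q\delta_0\|\le\|(e(-\xi X)-1)Q\delta_0\|+\|(e(\xi X)-1)A^tQ\delta_0\|.
\end{align*}
The orbit $\{A^tQ\delta_0\}$ is precompact, so the right side tends to $0$. By dominated convergence $\|(A_\xi^t-A^t)Q\|_2\to0$, a contradiction.
\end{proof}

\appendix
\section{}
\begin{proof}[Proof of Lemma \ref{tame}]
Put $\nu=s-d/2$. Let $T'$ have kernel $\phi_x\chi(x/L)$, where $\chi$ is a smooth, even, compactly supported function equal to $1$ near $0$. Let $G'=(T'+V-z)^{-1}$, and let $\partial=[X_j,\cdot\,]$ for a fixed $j$. Then
\begin{align*}
\|T'\|\le C,\qquad\|T-T'\|_2\le CL^{-\nu},\qquad\|\partial^mT'\|_2\le CL^{m-\nu}.
\end{align*}
The resolvent identity gives
\begin{align}\label{A1}
\|TGT-T'G'T'\|_2\le C(y^{-1}+y^{-2})L^{-\nu}.
\end{align}
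The Gagliardo-Nirenberg inequality for the symbol of $T'$ gives, for $1\le l\le m$,
\begin{align*}
\|\partial^lT'\|_{2m/l}\le C\|T'\|^{1-l/m}\|\partial^mT'\|_2^{l/m}\le CL^{(m-\nu)l/m}.
\end{align*}
Since $V$ commutes with $X_j$, we have $\partial G'=-G'(\partial T')G'$. So $\partial^m(T'G'T')$ is a finite sum of products. Each product contains between $1$ and $m+1$ factors $G'$, at most two factors $T'$, and factors $\partial^{l_1}T',\dots,\partial^{l_q}T'$ with $l_1+\dots+l_q=m$. H\"older's inequality yields
\begin{align}\label{A2}
\|\partial^m(T'G'T')\|_2\le C(y^{-1}+y^{-m-1})L^{m-\nu}.
\end{align}
For any covariant $B$,
\begin{align*}
\sum_{|x|\ge L}\E|B(0,x)|^2\le L^{-2m}\sum_{j=1}^d\|[X_j,\cdot\,]^mB\|_2^2.
\end{align*}
Apply this to $B=T'G'T'$ and use \eqref{A1} and \eqref{A2}.
\end{proof}

\begin{thebibliography}{CFKS87}
\bibitem[AM93]{AM93} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \textit{Comm. Math. Phys.} 157 (1993), 245--278.
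\bibitem[And58]{And58} P. W. Anderson, Absence of diffusion in certain random lattices, \textit{Phys. Rev.} 109 (1958), 1492--1505.
\bibitem[AW13]{AW13} M. Aizenman and S. Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs, \textit{J. Eur. Math. Soc.} 15 (2013), 1167--1222.
\bibitem[AW16]{AW16} M. Aizenman and S. Warzel, Boosted Simon-Wolff spectral criterion and resonant delocalization, \textit{Comm. Pure Appl. Math.} 69 (2016), 2195--2218.
\bibitem[BLS83]{BLS83} J. Bellissard, R. Lima and E. Scoppola, Localization in $\nu$-dimensional incommensurate structures, \textit{Comm. Math. Phys.} 88 (1983), 465--477.
\bibitem[CFKS87]{CFKS87} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, \textit{Schr\"odinger Operators}, Springer, 1987.
\bibitem[CL26]{CL26} W. Chen and Y. Liao, Long-range nonlinear sigma model for a singular quantum kicked rotor, arXiv:2608.17649.
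\bibitem[Cra83]{Cra83} W. Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, \textit{Comm. Math. Phys.} 88 (1983), 113--131.
\bibitem[CSW26]{CSW26} H. Cao, Y. Shi and P. Wang, Localization for Lipschitz monotone quasi-periodic operators with power-law hopping, arXiv:2611.17799.
\bibitem[FK86]{FK86} T. Fack and H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \textit{Pacific J. Math.} 123 (1986), 269--300.
\bibitem[GW05]{GW05} A. M. Garc\'ia-Garc\'ia and J. Wang, Anderson transition in quantum chaos, \textit{Phys. Rev. Lett.} 94 (2005), 244102.
\bibitem[Her83]{Her83} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \textit{Comment. Math. Helv.} 58 (1983), 453--502.
\bibitem[Hor90]{Hor90} L. H\"ormander, \textit{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
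\bibitem[ILM99]{ILM99} A. Iwanik, M. Lema\'nczyk and C. Mauduit, Piecewise absolutely continuous cocycles over irrational rotations, \textit{J. London Math. Soc.} 59 (1999), 171--187.
\bibitem[JS26a]{JS26a} H. Jiang and Y. Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724.
\bibitem[JS26b]{JS26b} H. Jiang and Y. Shi, Localization for Anderson models with power-law hopping at non-subcritical decay exponents, arXiv:2612.05335.
\bibitem[Kah85]{Kah85} J.-P. Kahane, \textit{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.
\bibitem[Lev90]{Lev90} L. S. Levitov, Delocalization of vibrational modes caused by electric dipole interaction, \textit{Phys. Rev. Lett.} 64 (1990), 547--550.
\bibitem[NKK19]{NKK19} P. A. Nosov, I. M. Khaymovich and V. E. Kravtsov, Correlation-induced localization, \textit{Phys. Rev. B} 99 (2019), 104203.
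\bibitem[Pos83]{Pos83} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, \textit{Comm. Math. Phys.} 88 (1983), 447--463.
\bibitem[Shi23]{Shi23} Y. Shi, Localization for almost-periodic operators with power-law long-range hopping: a Nash-Moser iteration type reducibility approach, \textit{Comm. Math. Phys.} 402 (2023), 1765--1806.
\bibitem[SW86]{SW86} B. Simon and T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \textit{Comm. Pure Appl. Math.} 39 (1986), 75--90.
\bibitem[vSW19]{vSW19} P. von Soosten and S. Warzel, Delocalization and continuous spectrum for ultrametric random operators, \textit{Ann. Henri Poincar\'e} 20 (2019), 2877--2898.
\bibitem[Zyg59]{Zyg59} A. Zygmund, \textit{Trigonometric Series}, Vol. I, 2nd ed., Cambridge University Press, 1959.
\end{thebibliography}

\end{document}
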